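\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\im}{Im}
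\usepackage{hyperref}

\begin{document}

\title{Global well-posedness of the energy-critical 3d periodic multiplicative stochastic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove scale-invariant Strichartz estimates, on time intervals of length one, for the Schr\"odinger operator with white noise potential on the 3 dimensional torus. We deduce that the defocusing quintic NLS with this potential is almost surely globally well-posed for all data of finite energy. The estimates come from a local law for the resolvent which reaches far beyond the mean free time.
\end{abstract}

\section{Introduction}

The subject of this paper is the defocusing quintic NLS (nonlinear Schr\"odinger equation)
\begin{equation}\label{eq:formal}
\begin{aligned}
i\partial_t u+\Delta u&=u\cdot\xi+|u|^4u\quad\text{on }\T^3,\\
u(0)&=u_0,
\end{aligned}
\end{equation}
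where $\T^3=\R^3/\Z^3$ and $\xi$ is real \textit{spatial white noise}. Three is the largest dimension in which white noise is a subcritical potential, and in this dimension the quintic power is \textit{energy-critical}.

Since $\xi$ only belongs to $\cC^{-3/2-\varepsilon}$, the equation has to be renormalised. Its linear part is then the \textit{Anderson Hamiltonian}
\[ H\ \text{``$=$''}\ -\Delta+\xi+\infty , \]
constructed by Allez and Chouk \cite{AC} in 2d, and by Gubinelli, Ugurcan and Zachhuber \cite{GUZ} and Labb\'e \cite{La} in 3d. We add a random constant to $H$ so that its lowest eigenvalue is $1$; this only changes the phase of solutions. The \textit{energy space} is $\cD^1:=\cD(\sqrt H)$, with norm $\|\sqrt H u\|_2$, and the energy is
\[ \cE(u):=\tfrac12\|u\|_{\cD^1}^2+\tfrac16\|u\|_6^6 . \]

On $\T^2$ the cubic equation was solved by Debussche and Weber \cite{DW}, and higher powers by Tzvetkov and Visciglia \cite{TV}. Strichartz estimates for $H$ with a loss of derivatives are due to Zachhuber \cite{Za} and to Mouzard and Zachhuber \cite{MZ}. In \cite{Za}, which is our starting point, they give global well-posedness in the energy space and in the domain of $H$ for every odd power.

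The literature in 3d is much more limited. Local well-posedness in $\cD(H)$ goes back to \cite{GUZ}. De Vecchi, Ji and Zachhuber \cite{DVJZ} proved a Strichartz estimate with loss on $\T^3$, and global well-posedness for Hartree nonlinearities with enough smoothing. On $\R^3$, Mouzard and Zachhuber \cite{MZ2} recently obtained existence of energy solutions for power nonlinearities, and uniqueness for a class of Hartree nonlinearities. These works treat $H$ as a perturbation of the Laplacian on short time intervals. The resulting loss of derivatives rules out critical problems, even for small data.

Without noise, \eqref{eq:formal} is globally well-posed on $\R^3$ by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, following Bourgain \cite{Bo99} in the radial case. On $\T^3$ this is due to Herr, Tataru and Tzvetkov \cite{HTT} for small data and to Ionescu and Pausader \cite{IP} in general. The periodic results rest on scale-invariant Strichartz estimates \cite{Bo93}, see also \cite{BD,KV}. Their proofs use the explicit eigenfunctions and eigenvalues of the Laplacian, which the noise destroys. We use the randomness of the potential in their place.

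By a solution on an interval $I\ni0$ we mean a function $u\in C(I;\cD^1)\cap L^4_{\rm loc}(I;L^\infty)$ such that
\begin{equation}\label{eq:mild}
u(t)=e^{-itH}u_0-i\int_0^te^{-i(t-s)H}|u|^4u(s)\,ds\quad\text{in }L^2 .
\end{equation}
Global well-posedness (GWP) means that there is a unique solution on $\R$ and that it depends continuously on $u_0$. Our main results are the following. They hold on one event of probability one, which does not depend on the data.

\begin{theorem}[3d scale-invariant Anderson Strichartz estimates]\label{thm:str}
There is a deterministic $p_0<4$ such that almost surely, for $p_0\le p\le\infty$ and all dyadic $N\ge1$,
\begin{equation}\label{eq:str}
\|e^{-itH}\one_{[N^2,4N^2)}(H)f\|_{L^p_{[0,1]}L^\infty}\lesssim N^{\frac32-\frac2p}\|f\|_2 .
\end{equation}
Moreover $\|e^{-itH}f\|_{L^4_{[0,1]}L^\infty}+\|e^{-itH}f\|_{L^{10}_{[0,1]}L^{10}}\lesssim\|f\|_{\cD^1}$.
\end{theorem}

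\begin{theorem}[Local law and dispersion]\label{thm:law}
Almost surely, for all $E\ge1$ and $x,y\in\T^3$,
\begin{equation}\label{eq:law}
\Big|\im(H-E-i)^{-1}(x,y)-\frac{\sin(\sqrt E|x-y|)}{4\pi|x-y|}\Big|\lesssim E^{\frac12-\frac1{600}} .
\end{equation}
For $\chi\in C_c^\infty(0,\infty)$, $N\ge1$ and $|t|\le1$,
\begin{equation}\label{eq:disp}
\|e^{-itH}\chi(H/N^2)\|_{L^1\to L^\infty}\lesssim_\chi\min(N^3,|t|^{-\frac32})+N^{3-\frac1{300}} .
\end{equation}
\end{theorem}

\begin{theorem}[3d energy-critical GWP]\label{thm:gwp}
Almost surely, for every $u_0\in\cD^1$ equation \eqref{eq:mild} has a unique global solution. It conserves mass and energy, and
\[ \sup_{t\in\R}\|u\|_{L^4_{[t,t+1]}L^\infty}\le C(\xi,\cE(u_0)). \]
For every $T$ the map $u_0\mapsto u\in C([-T,T];\cD^1)$ is Lipschitz on bounded subsets of $\cD^1$. If $u_0\in\cD(H)$, then $u(t)\in\cD(H)$ for all $t$ and $\|Hu(t)\|_2$ grows at most exponentially.
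\end{theorem}

\begin{remark}
The power of $N$ in \eqref{eq:str} is the same as on $\R^3$ without potential. We only obtain $p_0$ slightly below $4$, which is what the critical theory needs, and we do not determine the optimal range. We also do not address uniqueness without the condition $u\in L^4_{\rm loc}L^\infty$, or the convergence of solutions of the regularised nonlinear equations.
\end{remark}

\begin{remark}
The closest precursor of our linear analysis is the work of Black, Drogin and Hern\'andez \cite{BDH} on the lattice Anderson model. They pass the mean free time by a small power, and from them we take the idea of controlling fluctuations of the resolvent by its $L^p\to L^q$ bounds. Moving the spectral parameter along a characteristic while the randomness is switched on is a method from random matrix theory, see \cite{SW,YY}. Here it is combined with a refined Stein--Tomas inequality, in the spirit of \cite{MVV,FLS}, and with a matrix martingale bound for the entrywise square of the resolvent. This combination takes us from the mean free time $1/N$ to time one.
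\end{remark}

Section \ref{sec:classical} recalls the deterministic results that we use and explains the strategy. In Section \ref{sec:anderson} we describe $H$ and remove the very high frequencies of the noise from the problem. Theorems \ref{thm:str} and \ref{thm:law} are proved in Section \ref{sec:str}, and Theorem \ref{thm:gwp} in Section \ref{sec:nls}. The appendices contain the martingale inequality and the refined Stein--Tomas inequality.

\medskip\noindent\textbf{Notations and conventions}\\
We write $\|\cdot\|_r$ for the norm of $L^r(\T^3)$, $\cH^s$ and $\cC^s$ for the Sobolev and H\"older--Besov spaces, and $\cC^{s-}=\bigcap_{\varepsilon>0}\cC^{s-\varepsilon}$. The distance on the torus is $|x-y|$, and frequencies lie in $2\pi\Z^3$. The pairing $(f,g)=\int fg$ is \textit{bilinear}. Operators are identified with their kernels; $A^t$ is the transpose, and $A$ is called symmetric if $A=A^t$. The norm of $A:L^r\to L^q$ is $\|A\|_{r\to q}$, and $O_{r\to q}(a)$ is an operator for which this norm is $O(a)$. The pointwise product of two kernels is $A\odot B$. By Schur's test,
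\begin{equation}\label{eq:schur}
\|A\odot B\|_{r\to r}\le\|A\|_{\rc}\|B\|_{\rc},\qquad\text{where }\|A\|_{\rc}:=\max(\|A\|_{1\to2},\|A\|_{2\to\infty}).
\end{equation}

Implicit constants may depend on the realisation of the noise, but never on $N$. We write $a\lessapprox b$, or $a=\tO(b)$, if $a\lesssim_\varepsilon N^\varepsilon b$ for every $\varepsilon>0$. In Sections \ref{sec:anderson} and \ref{sec:str}, statements involving $N$ hold \textbf{almost surely for all sufficiently large dyadic $N$}; the Borel--Cantelli lemma is used without further mention. The \textit{grid} is $N^{-2}\Z^3/\Z^3$. The supremum of a trigonometric polynomial of degree $O(N)$ is comparable to its maximum on the grid.

\section{Classical estimates and the mean free time}\label{sec:classical}

We need three deterministic results. On the torus, the first one follows from Poisson summation.

\begin{theorem}[Short time dispersion, \cite{BGT}]\label{thm:bgt}
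For $\chi\in C_c^\infty(\R)$ and $|t|\le1/N$, the kernel of $\chi(-\Delta/N^2)e^{it\Delta}$ on $\T^3$ is $O(\min(N^3,|t|^{-3/2}))$.
\end{theorem}

The second is Tao's bilinear restriction theorem for elliptic surfaces. We state it for a sphere, after the usual parabolic rescaling \cite{TVV}.

\begin{theorem}[Bilinear restriction, {\cite[Theorem 1.1 and the concluding remarks]{Ta}}]\label{thm:tao}
Let $E\sim N^2$, $q>5/3$ and
\[ Tf(x)=\int_{\R^2}e^{ix'\cdot p'+ix_3\sqrt{E-|p'|^2}}f(p')\,dp' . \]
Let $f,g$ be supported in $|p'|\le cN$, with $c$ small, and in two squares of side $\ell$ at distance $\sim\ell$. Then
\[ \|Tf\,Tg\|_{L^q(\R^3)}\lesssim\ell^2(\ell^4/N)^{-1/q}\|f\|_{L^2}\|g\|_{L^2}. \]
\end{theorem}

\begin{theorem}[Euclidean GWP, {\cite[Theorem 1.1 and Section 3]{CKSTT}}]\label{thm:ckstt}
For $f\in\cH^1(\R^3)$ the equation $i\partial_tU+\Delta U=|U|^4U$, $U(0)=f$, has a global solution $U\in C(\R;\cH^1)$ which conserves mass. Its norms in $L^4_\R L^\infty$ and $L^{10}_\R L^{10}$ are bounded in terms of an upper bound for the energy of $f$.
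\end{theorem}

In particular $|U|^4U\in L^1_\R L^2$, so $e^{-it\Delta}U(t)$ converges in $L^2(\R^3)$ as $t\to\infty$.

We now sketch the strategy. The norm $L^4L^\infty$ is the natural one, because $\||u|^4w\|_{L^1L^2}\le\|u\|_{L^4L^\infty}^4\|w\|_{L^\infty L^2}$. White noise scatters a wave of frequency $N$ after a mean free time of order $1/N$, so a comparison with the free flow cannot last longer than that. Adding up $N$ such intervals costs a factor $N^{1/p}$ in \eqref{eq:str}.

To reach time $1/\eta$ one has to control $G=(H-E-i\eta)^{-1}$ for $E\sim N^2$. We switch on the noise as a Brownian motion, and at the same time decrease the imaginary part of the spectral parameter from about $N$ to $\eta$. The rate is chosen so that $G$ stays constant to leading order. There are then two errors.

The first is a martingale, governed by the $L^4$ norms of functions $Gf$. At $\eta=1$ the Stein--Tomas inequality bounds it by exactly the size of the main term. But that inequality can only be saturated by functions which correlate with a Knapp example. There are polynomially many of those, so the bound we are proving excludes such a correlation, and we gain a power of $N$.

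The second error is a drift, caused by the fluctuation of $G(x,x)$. It is governed by the operator with kernel $G(x,y)^2$, whose norm we show to be much smaller than \eqref{eq:schur} predicts.

The martingale bounds fail only with exponentially small probability. We can therefore test $G$ against all sums of a large number of point masses, and this bounds the number of times at which a solution can be large.

\section{The Anderson Hamiltonian in 3 dimensions}\label{sec:anderson}

In this section and the next, $H$ denotes the operator \textit{before} the random shift. This makes no difference for \eqref{eq:str} and \eqref{eq:law}, and the deduction of \eqref{eq:disp} from \eqref{eq:law} applies to either operator.

\subsection{The ground state representation}

Set $X=(1-\Delta)^{-1}\xi\in\cC^{1/2-}$ and $X_2=(1-\Delta)^{-1}\wick{|\nabla X|^2}\in\cC^{1-}$, where the colons denote the Wick square. We use the construction of $H$ in the following form.

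\begin{theorem}[{\cite[Section 2.2]{GUZ}}, see also \cite{MvZ,MO}]\label{thm:constr}
For mollifications $\xi_\varepsilon$ and suitable deterministic constants $C_\varepsilon$, the operators $-\Delta+\xi_\varepsilon+C_\varepsilon$ converge in probability, in the norm resolvent sense, to a self-adjoint operator $H$ with compact resolvent. There are real $X'\in\cC^{3/2-}$ and $Z\in\cC^{-1/2-}$ such that, with $W_0=-X+X_2+X'$, the form domain is $e^{W_0}\cH^1$ and
\[ (\bar u,Hu)=\int e^{2W_0}|\nabla w|^2+(Z,|w|^2),\qquad u=e^{W_0}w . \]
\end{theorem}

We have included the factor $e^{2W_0}$ in $Z$. The one borderline product in it, $\nabla e^{2W_0}\cdot\nabla X'$, is defined from the resonant product of $\nabla X$ and $\nabla X'$ by paralinearisation and the commutator lemma.

\begin{lemma}\label{lem:ground}
The lowest eigenvalue $\lambda_0$ of $H$ has an eigenfunction $\phi=\exp(-X+X_2+X_3)$ with $X_3\in\cC^{5/4}$. The form domain is $\phi\cH^1$, and
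\begin{equation}\label{eq:ground}
(\bar u,Hu)=\int\phi^2|\nabla(u/\phi)|^2+\lambda_0\|u\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $Z=\nabla\cdot b+c$ with $b\in\cC^{1/3}$ and $c\in\R$. The form has a minimiser $e^{W_0}w$ on the unit sphere with $w\ge0$, and
\[ -\nabla\cdot(e^{2W_0}\nabla w-bw)-b\cdot\nabla w+cw=\lambda_0e^{2W_0}w . \]
The coefficients are in $\cC^{1/3}$. Schauder's estimate and Harnack's inequality \cite[Chapter 8]{GT} give $w\in\cC^{5/4}$ and $w>0$. Take $X_3=X'+\log w$. Testing the equation with $w|u/\phi|^2$ gives \eqref{eq:ground}.
\end{proof}

So $H$ is conjugate to a uniformly elliptic operator in divergence form. In particular $\cD^1\subset L^6$ and the heat kernel has Gaussian upper bounds. By \cite[Chapters 6 and 7]{Ou} this gives Bernstein's inequality
\begin{equation}\label{eq:bern}
\|\chi(H/N^2)\|_{r\to\infty}\lesssim N^{3/r},\qquad\chi\in C_c^\infty(\R),\quad 2\le r<\infty,\quad N\ge1 .
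\end{equation}

\subsection{Switching on the noise}\label{sec:setup}

Let $\Pi_K$ be the Fourier projection onto the cube $|p|_\infty\le K$. Its kernel has $L^1$ norm $O(\log^3K)$. Set
\[ \delta=\tfrac1{100},\qquad L=N^{1+\delta},\qquad c_K=\sum_{|q|_\infty\le K}(1+|q|^2)^{-1}. \]
On an extension of the probability space, let $(V_s)_{s\in[0,1]}$ be a standard Brownian motion in the real Hilbert space $\Pi_LL^2$, independent of $\xi-\Pi_L\xi$, with $V_1=\Pi_L\xi$. Define
\[ H_s=H-(V_1-V_s)-(1-s)c_L=H_0+V_s+sc_L . \]
By the convergence in Theorem \ref{thm:constr}, $H_0$ is a function of $\xi-\Pi_L\xi$. It is therefore independent of $V$.

Let $\eta\in[1,N]$ be dyadic, and let $E$ belong to a net of mesh $N^{-20}$ in $[N^2/2,5N^2]$. All estimates will be uniform in $E$, $\eta$ and $s$. We put
\begin{gather*}
m=\frac{i\sqrt E}{4\pi},\qquad z_s=E+i\eta+(1-s)m,\qquad\eta_s=\im z_s,\qquad\rho_s=\frac N{\eta_s},\\
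G_s=(H_s-z_s)^{-1},\qquad M=(-\Delta-z_0)^{-1},
\end{gather*}
and often drop the index $s$. Both resolvents are symmetric, and $G_1=(H-E-i\eta)^{-1}$. The function $\rho_s$ is increasing, takes values in $[\frac12,N]$, and satisfies
\begin{equation}\label{eq:rho}
\int_0^s\rho_{s'}^a\,ds'\lessapprox\rho_s^{a-1}\qquad(a\ge1).
\end{equation}

Let $\psi$ be a smooth radial Fourier cutoff at scale $A_0N$, with values in $[0,1]$, equal to $1$ for $|p|\le A_0N$ and to $0$ for $|p|\ge2A_0N$. Here $A_0\ge10$ is a large absolute constant. The main objects are
\[ \tG=\psi G\psi,\qquad\tM=\psi M\psi,\qquad D=\tG-\tM . \]
We measure functions by
\[ \|w\|_\pm^2=\sum_p\omega(p)^{\pm1}|\hat w(p)|^2,\qquad\omega(p)=\big||p|^2-E\big|+N,\qquad\|f\|_\psi=\|\psi f\|_- . \]
Counting lattice points gives $\#\{\omega\le\Omega\}\lesssim N\Omega+\Omega^{3/2}$. We will often use
\begin{equation}\label{eq:elem}
N\|w\|_2+\|\nabla w\|_2\lesssim N^{\frac12}\|w\|_+,\qquad\|\psi f\|_2\lesssim N\|f\|_\psi,\qquad\|\delta_x\|_\psi\lessapprox N^{\frac12},
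\end{equation}
where $\delta_x$ is the point mass, as well as Ward's identity
\begin{equation}\label{eq:ward}
\|G\psi f\|_2^2=\eta_s^{-1}\im(\bar f,\tG f).
\end{equation}

Let $\cK$ be the kernel of $\Pi_L$. For a bounded operator $A$, let $\Sigma[A]=\sum_{|q|_\infty\le L}e^{iq\cdot x}Ae^{-iq\cdot x}$. Its kernel is $\cK(x-y)A(x,y)$. It\^o's formula in finite dimensions gives
\begin{equation}\label{eq:ito}
D_s=D_0+Y_s+\int_0^s\psi G\cV G\psi\,ds',\qquad Y_s=-\int_0^s\psi G\,dV\,G\psi,\qquad\cV=\Sigma[G]-c_L-m .
\end{equation}
The next lemma explains the choice of $m$.

\begin{lemma}\label{lem:free}\leavevmode
\begin{enumerate}[i.]
\item $M(x,y)=\frac{e^{i\sqrt E|x-y|}}{4\pi|x-y|}+O(1)$, $\|\tM\|_{1\to\infty}\lesssim N$ and $\|Mf\|_+\lesssim\|f\|_-$.
\item The Fourier multiplier $\Sigma[M]-c_L-m$ has symbol $O(L)$ everywhere, and $O(N^{1-\delta})$ on the support of $\psi$.
\item $\|M\odot M\|_{2\to2}\lesssim N^{-1/2}$.
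\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\sqrt{z_0}$, so that $\im k\sim1$ and $k=\sqrt E+O(1)$. The kernel of $M$ is the periodisation of $e^{ik|x|}/4\pi|x|$, and its symbol satisfies $|\hat M|\sim1/\omega$. This gives i.

The symbol of $\Sigma[M]$ is $\sum_{|q|_\infty\le L}\hat M(p+q)=O(L)$. Now let $|p|\lesssim N$ and $M'=(1-\Delta)^{-1}$. The sum of $\hat M-\hat M'$ over the whole lattice is $(M-M')(x,x)=m+O(1)$. The part outside the shifted cube is $O(N^2/L)$. Split $\hat M'$ smoothly into a part supported in $|q|\le L/2$ and a remainder with second derivatives $O(L^{-4})$. The sum of the first part over the shifted cube does not depend on $p$. For the remainder we use Taylor's formula in $p$; the linear term vanishes by symmetry. Hence $\sum_{|q|_\infty\le L}\hat M'(p+q)=c_L+O(N^2/L)$, which proves ii.

For iii, let $k_t^2=z_0-t(1-t)|q|^2$. Then $\im k_t\ge\im k$ and $|k_t|\gtrsim N^{1/2}$. By Feynman's formula and Poisson summation, the symbol of $M\odot M$ at $q$ is
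\[ \int_0^1\sum_p\frac{dt}{(|p-tq|^2-k_t^2)^2}=\int_0^1\sum_{n\in\Z^3}e^{itq\cdot n}\,\frac{ie^{ik_t|n|}}{8\pi k_t}\,dt=O(N^{-1/2}).\qedhere \]
\end{proof}

\subsection{Removing the high frequencies}

The renormalisation enters only through the next lemma. We write $U=O_\flat(a)$ if $U=b_0+N^{-1}\nabla\cdot b$ with $\|b_0\|_\infty+\|b\|_\infty\lesssim a$.

\begin{lemma}\label{lem:normal}
Fix $\tau\in(0,\delta]$ and let $K=N^{1+\tau}$. For each $s$ there is a real function $W$, with $\Pi_KW=0$ and $\|W\|_\infty\lessapprox K^{-1/2}$, such that the form domain is $e^W\cH^1$ and, as forms on $\cH^1$,
\[ e^WH_se^W=-\nabla\cdot e^{2W}\nabla+\Pi_KV_s+sc_K+U . \]
Here $U=O_\flat(N^{11/10})$ and $\|\Pi_{10N}U\|_\infty\lessapprox N^{1-\tau/2}$.
\end{lemma}

\begin{proof}
Write $-X=A+B$ and $\log\phi=W+\Psi$, where
\begin{align*}
A&=-(1-\Delta)^{-1}(1-\Pi_K)(\xi-V_1+V_s),& W&=A+(1-\Pi_K)(X_2+X_3),\\
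B&=-(1-\Delta)^{-1}(V_1-V_s+\Pi_KV_s),&\Psi&=B+\Pi_K(X_2+X_3).
\end{align*}
Gaussian tail bounds, Doob's inequality in $s$ and the regularity of $X,X_2,X_3$ give, in $L^\infty$,
\begin{gather*}
A=\tO(K^{-\frac12}),\qquad e^{2W}-1-2A=\tO(K^{-1}),\qquad\Pi_KV_s=\tO(K^{\frac32}),\qquad V_s=\tO(L^{\frac32}),\\
B=\tO(1),\quad\nabla B=\tO(L^{\frac12}),\quad\nabla(\Psi-B)=\tO(1),\quad\Delta(\Psi-B)=-\Pi_K\wick{|\nabla X|^2}+\tO(K^{\frac34}).
\end{gather*}
The function $\Psi$ is smooth. Inserting $u=e^Ww$ in \eqref{eq:ground}, we find that $e^WH_se^W+\nabla\cdot e^{2W}\nabla$ is the potential
\[ \nabla\cdot(e^{2W}\nabla\Psi)+e^{2W}\big(|\nabla\Psi|^2+\lambda_0-V_1+V_s-(1-s)c_L\big). \]
By the bounds above and $\Delta B=B+V_1-V_s+\Pi_KV_s$, this equals
\[ (1+2A)\Pi_KV_s+|\nabla B|^2+2\nabla A\cdot\nabla B-\Pi_K\wick{|\nabla X|^2}-(1-s)c_L+O_\flat(N^{4/5}). \]
Since $\nabla A\cdot\nabla B=\nabla\cdot(A\nabla B)-A\Delta B$, we get $U=O_\flat(N^{11/10})$. Next, computing expectations in Fourier variables gives
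\[ |\nabla B|^2+2\nabla A\cdot\nabla B=\wick{|\nabla X|^2}-\wick{|\nabla A|^2}+sc_K+(1-s)c_L+O(1). \]
Therefore
\[ \Pi_{10N}U=\Pi_{10N}\big(2A\,\Pi_KV_s-\wick{|\nabla A|^2}\big)+\tO(N^{4/5}). \]
At each point the first term is a martingale in $s$ with values in the second Wiener chaos. Its variance is $\lesssim N^3\sum_{|q|_\infty>K}|q|^{-4}\lesssim N^{2-\tau}$. Hypercontractivity, Doob's inequality and a union bound over the grid finish the proof.
\end{proof}

For $N\le K\le L$, with $K$ either a fixed power or a fixed multiple of $N$, we also have
\begin{equation}\label{eq:V}
|(w',(\Pi_KV_s)w)|\lessapprox K^{\frac12}\big(\|w\|_2\|w'\|_++\|w\|_+\|w'\|_2\big).
\end{equation}
Indeed, for dyadic $\Omega\lesssim K^2$ the compression of $\Pi_KV_s$ to the frequencies $\{\omega\le\Omega\}$ is a matrix martingale with bracket at most $2\#\{\omega\le\Omega\}\lesssim K\Omega$. By Lemma \ref{lem:mart} its norm is $\tO(\sqrt{K\Omega})$. Now split $w$ and $w'$ dyadically in $\omega$, and use $\|\Pi_KV_s\|_\infty\lessapprox K^{3/2}$ when one of the two pieces lies in $\{\omega\gtrsim K^2\}$.

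\begin{proposition}\label{prop:apriori}
For all $f,g$,
\begin{align}
|(g,D_0f)|&\lessapprox N^{-\delta/2}\|f\|_\psi\|g\|_\psi,\label{eq:init}\\
|(g,\tG_sf)|&\lessapprox\|g\|_\psi\big(\|f\|_\psi+N^{\frac12}\|G_s\psi f\|_2\big).\label{eq:apriori}
\end{align}
\end{proposition}

\begin{proof}
With $a=e^{2W}-1$, Lemma \ref{lem:normal} gives
\[ e^W(H_s-z_s)e^W=-\Delta-z_s+\Pi_KV_s+sc_K+Q,\qquad Q=-\nabla\cdot a\nabla-z_sa+U . \]
We claim that
\begin{equation}\label{eq:Q}
\|Qw\|_-\lessapprox N^{-\tau/2}\|w\|_+,\qquad\|(e^W-1)\psi f\|_-\lessapprox N^{-\tau/2}\|f\|_\psi .
\end{equation}
The second bound follows from \eqref{eq:elem}. For the first, let $\|w\|_+=\|w'\|_+=1$ and consider $(w',Qw)$. The function $a-2W=\tO(K^{-1})$ contributes $\tO(N/K)$. In the terms with $2W$, one of the two factors has frequency $|p|_\infty>K/2$. Such a factor $h$ satisfies $K\|h\|_2+\|\nabla h\|_2\lesssim1$, so these terms are $\tO(K^{-1/2}N^{1/2})$. Finally, $(U,\Pi_{5N}w\,\Pi_{5N}w')=\tO(N^{-\tau/2})$. In the other terms of $(U,ww')$ one factor satisfies $N\|h\|_2+\|\nabla h\|_2\lesssim1$, so they are $O(N^{11/10-3/2})$. This proves \eqref{eq:Q}.

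For $s=0$ and $\tau=\delta$ we have $G_0=e^W(-\Delta-z_0+Q)^{-1}e^W$. A Neumann series gives \eqref{eq:init}.

For general $s$, let $w=e^{-W}G\psi f$. By changing the phases of the Fourier coefficients of $\bar w$ we obtain $w'$ with $(w',(-\Delta-z_0)w)\sim\|w\|_+^2$. Test the equation for $w$ with $w'$, use \eqref{eq:V} and $|z_s-z_0|+c_K\lesssim K$, and absorb the term with $Q$. This gives
\[ \|w\|_+\lessapprox\|f\|_\psi+N^{\frac12+\tau}\|w\|_2 . \]
Since $(g,\tG f)=(e^W\psi g,w)$ and $\tau$ is arbitrary, \eqref{eq:apriori} follows.
\end{proof}

The last lemma of this section says that $G$ is determined by $\tG$ up to small errors.

\begin{lemma}\label{lem:high}\leavevmode
\begin{enumerate}[i.]
\item Let $M_*=(N^2-\Delta)^{-1}$ and $R=(H_s+N^2)^{-1}-M_*$. Then $\|R\|_{r\to r}\lesssim N^{-7/3}$ for $1\le r\le\infty$, and $\|R\|_{\rc}\lesssim N^{-5/6}$.
\item For $r\in\{2,4\}$ we have $\|(1-\psi)M\psi f\|_r\lesssim N^{\frac12-\frac3r}\|f\|_\psi$ and
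\begin{align*}
\|(1-\psi)(G-M)\psi f\|_r&\lesssim N^{-\frac13}\big(\|G\psi f\|_r+N^{\frac12-\frac3r}\|f\|_\psi\big),\\
\|G\psi f\|_r&\lesssim\|\tG f\|_r+N^{\frac12-\frac3r}\|f\|_\psi .
\end{align*}
\item Suppose that $\|D\|_{1\to\infty}\le N$. Then
\begin{gather}
\|G\|_{\rc}\lesssim\rho^{\frac12},\qquad\|(1-\psi)G\|_{\rc}\lesssim N^{-\frac13}\rho^{\frac12},\label{eq:rc}\\
G-M=D+O_{1\to\infty}(N^{\frac23})+O_{1\to2}(N^{-\frac56}),\label{eq:GMD}\\
\|(\cV-\Sigma[D])G\psi f\|_2\lesssim N^{1-\delta}\big(\|G\psi f\|_2+N^{-\frac12}\|f\|_\psi\big).\label{eq:drift}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
For $1<q<\infty$, give $W^{1,q}$ the norm $\|\nabla w\|_q+N\|w\|_q$. Then $M_*:(W^{1,q'})^*\to W^{1,q}$ is bounded uniformly in $N$. By Lemma \ref{lem:normal}, $e^W(H_s+N^2)e^W-(N^2-\Delta)$ has norm $O(N^{-2/5})$ in the opposite direction. So the inverse of $e^W(H_s+N^2)e^W$ is $M_*+O(N^{-2/5})$ as a map $(W^{1,q'})^*\to W^{1,q}$. We now use $e^W=1+O(N^{-2/5})$ and the Sobolev embeddings
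\[ \|w\|_\infty\lesssim N^{\frac3q-1}\|w\|_{W^{1,q}}\quad(q>3),\qquad\|w\|_2\lesssim N^{-\frac14}\|w\|_{W^{1,4/3}} . \]
The choice $q=45$ bounds $\|R\|_{\infty\to\infty}$, and $q=4$ bounds $\|R\|_{2\to\infty}$. Symmetry and interpolation give i.

Let $\beta=z_s+N^2$. The resolvent identity reads $(1-\beta M_*)G=M_*+R+\beta RG$. We apply the multiplier $(1-\psi)(1-\beta M_*)^{-1}$, which is uniformly bounded on every $L^r$, and use $|z_s-z_0|\lesssim N$. This gives
\begin{equation}\label{eq:elim}
(1-\psi)G=(1-\psi)M+R_1+R_2G,
\end{equation}
where $R_1$ satisfies the same bounds as $R$, and $\|R_2\|_{r\to r}\lesssim N^{-1/3}$ for all $r$. Since $\|(1-\psi)M\|_{r\to r}\lesssim N^{-2}$ and $N^{-2}\|\psi f\|_r\lesssim N^{1/2-3/r}\|f\|_\psi$, we obtain ii.

For iii, let $J=(1-R_2)^{-1}$. By \eqref{eq:elim} and its transpose,
\[ G=J\big(\psi G+(1-\psi)M+R_1\big),\qquad\psi G=\big(\tG+\psi(1-\psi)M+\psi R_1^t\big)J^t . \]
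We have $\|\tG\|_{1\to\infty}\lesssim N$ and $\|(1-\psi)M\|_{\rc}\lesssim N^{-1/2}$. Ward's identity gives $\|\psi G\|_{2\to\infty}\lesssim\rho^{1/2}$. The first formula, symmetry and \eqref{eq:elim} now give \eqref{eq:rc}. Inserting the second formula in the first, and replacing $J$ and $J^t$ by $1$, gives \eqref{eq:GMD}.

The kernel $G-M-D$ is symmetric, so Schur's test and \eqref{eq:GMD} yield
\[ \|\Sigma[G-M-D]\|_{2\to2}\lesssim\|\cK\|_1N^{\frac23}+\|\cK\|_2N^{-\frac56}\lesssim N^{\frac34}. \]
With Lemma \ref{lem:free}.ii we get $\|(\cV-\Sigma[D])u\|_2\lesssim N^{1-\delta}\|u\|_2+L\|(1-\psi)u\|_2$. Now \eqref{eq:drift} follows from ii.
\end{proof}

\section{Strichartz estimates for the Anderson Hamiltonian}\label{sec:str}

\subsection{The local law}

Let $\cF_0$ consist of the functions of Lemma \ref{lem:ST}, their conjugates, and the point masses $\delta_x/\|\delta_x\|_\psi$ with $x$ in the grid. This is a deterministic family of $N^{O(1)}$ elements with $\|f\|_\psi\le1$. For $w$ in the range of $\psi$, that lemma gives
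\begin{equation}\label{eq:ST}
\|w\|_4\lessapprox N^{-\frac14}\|w\|_+^{\frac78}\max_{g\in\cF_0}|(g,w)|^{\frac18},\qquad\|w\|_4\lessapprox N^{-\frac14}\|w\|_+ .
\end{equation}
Set $v(x)=D(x,x)$. We first isolate the step which is common to two bootstrap arguments.

\begin{lemma}\label{lem:step}
Let $1\le n\le N^2$. Let $\cF\supset\cF_0$ be a deterministic family of $N^{O(n)}$ elements with $\|f\|_\psi\le1$, closed under conjugation. Suppose that on $[0,s_*]$ we have $\|D\|_{1\to\infty}\le N$ and $|(g,Df)|\le1$ for all $f,g\in\cF$. Then for $s\le s_*$ and $f,g\in\cF$ we have $\|G\psi f\|_2^2\lesssim\rho/N$ and
\begin{equation}\label{eq:step}
(g,D_sf)=\int_0^s(\tG g,v\,\tG f)\,ds'+\tO\big(N^{-\delta/2}+(n/N)^{\frac12}\rho_s^{\frac38}\big).
\end{equation}
\end{lemma}

\begin{proof}
The $L^2$ bound is Ward's identity. By \eqref{eq:apriori} and duality, $\|\tG f\|_+\lessapprox\rho^{1/2}$. Since $|(g,\tG f)|\lesssim1$ for $g\in\cF_0$, \eqref{eq:ST} and Lemma \ref{lem:high}.ii give
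\[ \|G\psi f\|_4\lessapprox N^{-\frac14}\rho^{\frac7{16}} . \]
By Bessel's inequality, the bracket of the martingale $(g,Yf)$ is at most
\begin{equation}\label{eq:bracket}
2\int_0^s\|G\psi f\cdot G\psi g\|_2^2\,ds' .
\end{equation}
By \eqref{eq:rho} this is $\tO(N^{-1}\rho_s^{3/4})$. Lemma \ref{lem:mart} gives $|(g,Y_sf)|\lessapprox(n/N)^{1/2}\rho_s^{3/8}$. Note that the conclusion of that lemma is pathwise, so $s_*$ need not be a stopping time.

The initial value in \eqref{eq:ito} is bounded by \eqref{eq:init}. In the drift we first replace $\cV$ by $\Sigma[D]$, using \eqref{eq:drift}. Then we replace $G\psi f$ and $G\psi g$ by $\tG f$ and $\tG g$, using Lemma \ref{lem:high}.ii and
\begin{equation}\label{eq:SigmaD}
\|\Sigma[D]\|_{2\to2}\le\|\cK\|_1\|D\|_{1\to\infty}\lessapprox\|D\|_{1\to\infty}.
\end{equation}
The error is $\tO(N^{-\delta}\rho)$, whose integral is $\tO(N^{-\delta})$. Finally $\Sigma[D]\tG f=v\,\tG f$, because $y\mapsto D(x,y)\tG f(y)$ has frequencies $O(N)$ and is therefore reproduced by $\cK$.
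\end{proof}

\begin{proposition}\label{prop:law}
For all $s\in[0,1]$,
\[ \alpha_s:=\max_{f,g\in\cF_0}|(g,D_sf)|\lessapprox N^{-\delta/2},\qquad\|D_s\|_{1\to\infty}\lessapprox N^{1-\delta/2}. \]
\end{proposition}

\begin{proof}
Since $\cF_0$ contains the point masses, $\|D\|_{1\to\infty}\lessapprox N\alpha$. Define
\[ S=\tG\odot\tG,\qquad\sigma_s=\|S_s\|_{2\to2}/\rho_s . \]
By \eqref{eq:init} and \eqref{eq:elem}, $\alpha_0+\|D_0\|_{\rc}\lessapprox N^{-\delta/2}$. Also $\|M\|_{\rc}\lesssim1$ and $\|M-\tM\|_{\rc}\lesssim N^{-1/2}$. So \eqref{eq:schur} and Lemma \ref{lem:free}.iii give $\sigma_0\lessapprox N^{-\delta/2}$. Suppose that
\begin{equation}\label{eq:boot}
\alpha_s\le N^{-\delta/3},\qquad\sigma_s\le N^{-\delta/4}\qquad\text{for }s\le s_* .
\end{equation}
We show that then $\sigma_s\lessapprox N^{-\delta/3}$ and $\alpha_s\lessapprox N^{-\delta/2}$ for $s\le s_*$. By continuity, this proves the proposition.

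\medskip\noindent\textit{The bound on $\sigma$.}
Let $\Gamma=\psi G$ and $\Gamma_h(x,w)=\Gamma(x,w+h)$. It\^o's formula gives
\[ dS=2\,\tG\odot dY+2\,\tG\odot(\psi G\cV G\psi)\,ds+\Big(\int_{\T^3}\cK(h)(\Gamma\odot\Gamma_h)(\Gamma\odot\Gamma_h)^t\,dh\Big)ds . \]
If $\Gamma$ is replaced by $\tG$ in the last term, the integral becomes exactly $S^2$, again because $\cK$ reproduces frequencies $O(N)$. By \eqref{eq:schur} and \eqref{eq:rc} this replacement costs $\tO(N^{-1/3}\rho^2)$ in operator norm. So the last integral has norm $\tO(N^{-\delta/2}\rho^2)$.

The operator $\psi G\cV G\psi$ is symmetric. By \eqref{eq:drift} and \eqref{eq:SigmaD},
\[ \|\psi G\cV G\psi\|_{1\to2}\le\eta_s^{-1}\sup_x\|\cV G\psi\delta_x\|_2\lessapprox N^{-\delta/3}\rho^{\frac32}. \]
By \eqref{eq:schur}, the second term therefore has norm $\tO(N^{-\delta/3}\rho^2)\,ds$.

For the martingale term, let $\gamma_w$ be multiplication by the function $\Gamma(\cdot,w)=\psi G\delta_w$. Then
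\[ \tG\odot dY=-\int_{\T^3}A_w\,dV(w)\,dw,\qquad A_w=\gamma_w\tG\gamma_w . \]
Split the kernel of $M$ at distance $N^{-2/3}$ from the diagonal and use \eqref{eq:GMD}. This writes $\Gamma(\cdot,w)$ as the sum of a function of size $\tO(N^{1-\delta/3})$ in $L^\infty$ and one of size $O(N^{-1/3})$ in $L^2$. Hence
\[ \|\gamma_w\tG\|_{2\to2}\lessapprox N^{1-\delta/3}\eta_s^{-1}+N^{-\frac13}\|\tG\|_{2\to\infty}\lessapprox N^{-\delta/3}\rho . \]
Also $\int\|\gamma_wf\|_2^2\,dw\le\|\Gamma\|_{2\to\infty}^2\|f\|_2^2\lesssim\rho\|f\|_2^2$. It follows that
\[ \Big\|\int A_w^*A_w\,dw\Big\|_{2\to2}\lessapprox N^{-2\delta/3}\rho^3 . \]
The same holds for $A_wA_w^*$, since $A_w$ is symmetric. By Bessel's inequality and \eqref{eq:rho}, the bracket of $\int\tG\odot dY$ is $\tO(N^{-2\delta/3}\rho_s^2)$. This martingale acts on a fixed space of dimension $O(N^3)$, so Lemma \ref{lem:mart} bounds its norm by $\tO(N^{-\delta/3}\rho_s)$. Integrating the two drift terms with \eqref{eq:rho}, we conclude that $\sigma_s\lessapprox N^{-\delta/3}$.

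\medskip\noindent\textit{The bound on $\alpha$.}
Apply Lemma \ref{lem:step} with $\cF=\cF_0$ and $n=1$. As $\rho\le N$, the error in \eqref{eq:step} is $\tO(N^{-\delta/2}+N^{-1/8})$. Taking point masses for $f=g$ gives
\[ v_s=\int_0^sSv\,ds'+\tO(N^{1-\delta/2}) \]
on the grid, and hence in $L^\infty$. We have $\|S\|_{\infty\to\infty}\lesssim\rho$ by \eqref{eq:schur}. Interpolating with \eqref{eq:boot}, for each fixed $r\in[2,\infty)$,
\[ \int_0^{s_*}\|S\|_{r\to r}\,ds\lessapprox N^{-\delta/(2r)} . \]
So the integral can be absorbed, and $\|v_s\|_r\lessapprox N^{1-\delta/2}$. Since $\|v\|_\infty\lesssim N^{3/r}\|v\|_r$ and $r$ is arbitrary, $\|v_s\|_\infty\lessapprox N^{1-\delta/2}$. Inserting this in \eqref{eq:step} gives $\alpha_s\lessapprox N^{-\delta/2}$.
\end{proof}

The estimates at $s=1$ which follow extend from the net to all $E\in[N^2/2,5N^2]$. This is a consequence of the resolvent identity, \eqref{eq:elem} and the crude bounds $\|G_1\|_{2\to2}\le1$ and $\|G_1\|_{\rc}\lesssim N^2$.

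\begin{proof}[Proof of Theorem \ref{thm:law}]
Take $s=\eta=1$. We have $\im G=G^*G$ and $\im\tG=(G\psi)^*G\psi$. By \eqref{eq:rc} their kernels differ by $O(N^{2/3})$. The kernels of $\im M$ and $\im\tM$ differ by $O(\sum_{|p|\ge N}N|p|^{-4})=O(1)$. Proposition \ref{prop:law} and Lemma \ref{lem:free}.i now give \eqref{eq:law} with error $O(N^{1-\delta/3})$. For bounded $E$ it follows from \eqref{eq:bern}.

For $\lambda\in\R$, the Fourier transform of the Poisson kernel gives
\[ \frac1\pi\int\frac{\chi(E/N^2)e^{-itE}}{(\lambda-E)^2+1}\,dE=e^{-|t|}e^{-it\lambda}\chi(\lambda/N^2)+O\big(N^{-1}(1+|\lambda|/N^2)^{-2}\big). \]
We substitute $H$ for $\lambda$. By \eqref{eq:bern} the error has kernel $O(N^2)$. By \eqref{eq:law} the left-hand side is, up to $O(N^{3-1/300})$, the kernel of $e^{it\Delta}\chi(-\Delta/N^2)$ on $\R^3$ at distance $|x-y|$. This proves \eqref{eq:disp}.
\end{proof}

\subsection{Sums of many point masses}

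We call $f=\sum_{j=1}^nb_j\delta_{x_j}$ \textit{$n$-sparse} if the $x_j$ are grid points, not necessarily distinct.

\begin{proposition}\label{prop:sparse}
The following hold simultaneously for all $n$-sparse $f$.
\begin{enumerate}[i.]
\item Fix $\varepsilon>0$. If $n(N/\eta)^{3/4}\le N^{1-\varepsilon}$, then $|(\bar f,\tG_1f)|\lesssim\|f\|_\psi^2$.
\item There is an absolute constant $\kappa>0$ such that, if $\eta\sim N^{1-\kappa}$ and $n=N^2/\eta$, then
\[ |(\bar f,\tG_1f)|\lessapprox N^{\kappa/2}\Big(\|f\|_\psi^2+N\sum_j|b_j|^2\Big). \]
\end{enumerate}
\end{proposition}

\begin{proof}
For each of the $N^{6n}$ choices of the points, the right-hand sides define Hilbert seminorms on $\mathbb C^n$, where we omit the factor $N^{\kappa/2}$. Choose a $\frac14$-net with at most $9^{2n}$ elements in each unit ball. It is enough to bound $(\bar g,\tG_1f)$ for $f,g$ in these nets.

For i, let $\cF$ consist of $\cF_0$, the nets and their conjugates. As long as $\max_{\cF}|(g,D_sf)|\le1$, Lemma \ref{lem:step} and Proposition \ref{prop:law} bound this maximum by $\tO(N^{-\delta/2}+N^{-\varepsilon/2})$. By \eqref{eq:init} and continuity it stays below $1$ up to $s=1$.

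In ii we have $n>N$, and this bootstrap does not close. Instead we show directly that
\begin{equation}\label{eq:L4sparse}
\|G_s\psi f\|_4\lessapprox N^{-\frac14}\qquad\text{if }\ \|f\|_\psi^2+N\sum_j|b_j|^2\le1 .
\end{equation}
Write $a\preceq b$ if $a\lesssim N^{C\kappa}b$ with an absolute constant $C$. Then $\rho\preceq1$. By \eqref{eq:ward} and \eqref{eq:apriori}, for \textit{every} $h$,
\[ \|\tG h\|_++N^{\frac12}\|G\psi h\|_2\preceq\|h\|_\psi . \]
We split off the first order term of the martingale and write \eqref{eq:ito} as
\[ \tG_s=\tM+Y_s^1+Y_s^2+R_s,\qquad Y_s^1=-\psi MV_sM\psi,\qquad Y_s^2=Y_s-Y_s^1 . \]
Here $R_s$ is the sum of $D_0$ and the drift. By \eqref{eq:init}, \eqref{eq:drift}, \eqref{eq:SigmaD} and Proposition \ref{prop:law},
\[ |(g,R_sh)|\preceq N^{-\delta/2}\|g\|_\psi\|h\|_\psi . \]
Only frequencies $O(N)$ of $V_s$ enter $Y^1$, so \eqref{eq:V} gives $\|Y^1h\|_+\lessapprox\|h\|_\psi$. By subtraction, $\|Y^2h\|_+\preceq\|h\|_\psi$.

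For $g\in\cF_0$, Proposition \ref{prop:law}, \eqref{eq:ST} and Lemma \ref{lem:high}.ii give
\[ \|(G-M)\psi g\|_4\preceq N^{-\frac14-\frac\delta{16}},\qquad\|M\psi g\|_4\lessapprox N^{-\frac14}. \]
The bracket of $(g,Y^2g')$ is at most $2\int\|G\psi g\cdot G\psi g'-M\psi g\cdot M\psi g'\|_2^2\,ds$. Hence
\[ |(g,Y^2g')|\preceq N^{-\frac12-\frac\delta{16}}\qquad\text{for }g,g'\in\cF_0 . \]
A function $f$ as in \eqref{eq:L4sparse} is a combination of elements of $\cF_0$ whose coefficients have $\ell^1$ norm $\lessapprox n^{1/2}\preceq N^{1/2}$. So $|(g,Y^2f)|\preceq N^{-\delta/16}$ for $g\in\cF_0$. A second use of \eqref{eq:ST} gives $\|Y^2f\|_4\preceq N^{-1/4-\delta/128}$.

If $\kappa$ is small enough, $Y^2f$ and $R_sf$ are thus $O(N^{-1/4})$ in $L^4$. The functions $\tM f$ and $Y^1f$ are $\tO(N^{-1/4})$ in $L^4$ by \eqref{eq:ST}. Together with Lemma \ref{lem:high}.ii this proves \eqref{eq:L4sparse}.

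For $f,g$ in the nets, \eqref{eq:bracket}, \eqref{eq:L4sparse} and Lemma \ref{lem:mart} now give $|(\bar g,Y_1f)|\lessapprox(n/N)^{1/2}\sim N^{\kappa/2}$. The contributions of $\tM$, of $D_0$ and of the drift are $O(1)$.
\end{proof}

\subsection{Counting large values}

Let $u(t)=e^{-itH}u_0$, where $\|u_0\|_2\le1$ and $u_0$ has spectrum in $[N^2,4N^2)$.

\begin{lemma}\label{lem:sample}
Let $t_1,\dots,t_n$ be $N^{-2}$-separated points in an interval of length $1/\eta$. Then $\sum_j\|\psi u(t_j)\|_\infty^2$ is $\tO(N^3)$ in case i of Proposition \ref{prop:sparse}, and $\tO(N^{3+\kappa/2})$ in case ii.
\end{lemma}

\begin{proof}
We may assume $t_j\in[0,1/\eta]$. By duality it suffices to bound $|\sum_jc_j\psi u(t_j,x_j)|^2$ for grid points $x_j$ and $\|c\|_{\ell^2}\le1$. Let $(e_\lambda)$ be a real orthonormal eigenbasis of $H$, and put
\[ f_E=\sum_jc_je^{-it_jE}\delta_{x_j},\qquad h_\lambda(E)=(\psi e_\lambda,f_E). \]
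By Cauchy--Schwarz and Sobolev's inequality in one variable, the quantity in question is at most
\[ \sum_{\lambda\in[N^2,4N^2)}|h_\lambda(\lambda)|^2\lesssim\sum_{\lambda\in[N^2,4N^2)}\frac1\eta\int_{\lambda-\eta}^{\lambda+\eta}\big(|h_\lambda|^2+|\eta h_\lambda'|^2\big)\,dE . \]
The function $\eta h_\lambda'$ has the same form as $h_\lambda$, with coefficients $-i\eta t_jc_j$. So the right-hand side is bounded by a constant times
\[ \sup_{\|c\|_{\ell^2}\le1}\int_{N^2/2}^{5N^2}\im\big(\bar f_E,\psi(H-E-i\eta)^{-1}\psi f_E\big)\,dE . \]
By Proposition \ref{prop:sparse} it remains to show that $\int\|f_E\|_\psi^2\,dE\lessapprox N^3$, where the seminorm is taken at energy $E$.

Choose a Schwartz function $\chi\ge\one_{[-1,1]}$ with $\hat\chi$ supported in $[-1,1]$. On the support of $\psi$ we have $1/\omega(p)\lesssim\sum_\Omega\Omega^{-1}\chi((|p|^2-E)/\Omega)$, with $\Omega$ dyadic and $N\le\Omega\lesssim N^2$. After integration over $E\in\R$, each $\Omega$ contributes at most a constant times
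\[ \sum_{|t_j-t_k|\le1/N}|c_j||c_k|\,\|\psi^2e^{i(t_j-t_k)\Delta}\|_{1\to\infty}. \]
This is $O(N^3)$ by Theorem \ref{thm:bgt} and Schur's test.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:str}]
We count large values, as in \cite{Bo93}. For dyadic $\mu\gtrsim1$ let
\[ \nu(\mu)=\#\{t\in N^{-2}\Z\cap[0,1):\ \|\psi u(t)\|_\infty^2\ge N^3/\mu\}. \]
We claim that $\nu(\mu)\lesssim\mu^{2-c}$ for an absolute constant $c>0$. There are three ranges.

Let $\mu\le N^{1/400}$. We use $\|\psi u\|_\infty\lesssim\|u\|_\infty$, a $TT^*$ argument and \eqref{eq:disp} with $\chi=1$ on $[1,4]$. They give $\nu N^3/\mu\lesssim N^3+\nu N^{3-1/300}$, and hence $\nu\lesssim\mu$.

Let $N^{1/400}\le\mu\le N^{1-\kappa/4}$. Choose $\eta\sim\max(1,\mu N^{-\kappa/16})$ and $n\sim\mu N^\varepsilon$, with $\varepsilon$ small and fixed. Then $n(N/\eta)^{3/4}\lesssim N^{1-\kappa/64+\varepsilon}$, so case i of Lemma \ref{lem:sample} applies. It shows that no interval of length $1/\eta$ contains $n$ of the times counted by $\nu$. Thus
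\[ \nu\le\eta n\lesssim N^\varepsilon(\mu+\mu^2N^{-\kappa/16})\lesssim\mu^{2-c}. \]

Let $\mu\ge N^{1-\kappa/4}$. Summing case ii of Lemma \ref{lem:sample} over $\eta\sim N^{1-\kappa}$ intervals gives $\nu\lessapprox\mu N^{1-\kappa/2}$, and again $\nu\lesssim\mu^{2-c}$.

The claim also holds for all time translates of $u$. So for $4-c\le p<\infty$,
\[ \|\psi u\|_{L^p_{[0,1]}L^\infty}^p\lesssim N^{\frac{3p}2-2}\sum_\mu\mu^{2-c-\frac p2}\lesssim N^{\frac{3p}2-2}. \]
To remove $\psi$, let $u'=(1+H/N^2)u$. This is a solution with the same spectral support and norm at most $5$. By Lemma \ref{lem:high}.i,
\[ \|(1-\psi)u(t)\|_\infty\le(CA_0^{-2}+o(1))\|u'(t)\|_\infty \]
with $C$ absolute. We take the supremum over $u_0$ and absorb this term, as $A_0$ is large. This proves \eqref{eq:str} for large $N$. The remaining $N$, and $p=\infty$, are covered by \eqref{eq:bern}. The last assertion of the theorem follows from \eqref{eq:str} by Lemmas \ref{lem:Z} and \ref{lem:lin} below.
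\end{proof}

\section{Well-posedness of the energy-critical stochastic NLS}\label{sec:nls}

From now on the realisation of the noise is fixed and $\lambda_0=1$. The only probabilistic inputs are Lemma \ref{lem:ground}, \eqref{eq:str} and \eqref{eq:disp}. Let $F(u)=|u|^4u$, and fix $p\in(3,4)$ with $p\ge p_0$. Let $1=\sum_{N\ge1}P_N$ be a smooth dyadic decomposition with respect to $\sqrt H$. From \eqref{eq:bern} we get
\begin{equation}\label{eq:agmon}
\|f\|_\infty^2\lesssim\|f\|_{\cD^1}\|Hf\|_2,\qquad\|F(f)\|_2\le\|f\|_\infty^2\|f\|_6^3\lesssim\|f\|_{\cD^1}^4\|Hf\|_2 .
\end{equation}

\subsection{Local theory at the critical regularity}

The nonlinearity does not map $\cD^1\cap L^\infty$ into $\cD^1$, since $\phi\notin\cH^1$. The same difficulty arises in 2d, where \cite{Za} resolves it by nonlinear interpolation. We replace the derivative in space by half a derivative in time, an idea used by Pecher \cite{Pe} for the deterministic NLS.

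Let $I$ be a compact interval with $|I|\le1$. For $u:I\to L^2$ set
\begin{align*}
d_N^q(u)&=N\sup_{0<h\le N^{-2}}\|u(\cdot+h)-u\|_{L^q(I\cap(I-h);L^2)},\\
x_N(u)&=N\|P_Nu\|_{L^\infty_IL^2}+N^{\frac2p-\frac12}\|P_Nu\|_{L^p_IL^\infty}+d_N^\infty(u).
\end{align*}
We use the norms
\[ \|u\|_{\sX}=\|x_N(u)\|_{\ell^2_N},\qquad\|f\|_{\sY}=\|f\|_{L^2_IL^2}+\|d_N^1(f)\|_{\ell^2_N},\qquad\|u\|_{\sZ}=\|u\|_{L^4_IL^\infty}+\|u\|_{L^{10}_IL^{10}} . \]
Elements of $\sX=\sX(I)$ are required to be continuous in $L^2$, so $\sX\subset C(I;\cD^1)$. The $\sX$ norm is subadditive over adjacent intervals. By dominated convergence it is continuous in the endpoints of $I$.

\begin{lemma}\label{lem:Z}
We have
\begin{gather}
\|u\|_{\sZ}\lesssim\|u\|_{\sX}^{p/4}\|u\|_{L^\infty L^6}^{1-p/4}\lesssim\|u\|_{\sX},\label{eq:Z}\\
\|u_1\cdots u_5\|_{\sY}\lesssim\sum_j\|u_j\|_{\sX}\prod_{k\ne j}\|u_k\|_{\sZ}.\label{eq:mult}
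\end{gather}
\end{lemma}

\begin{proof}
Let $b=\|u\|_{L^\infty L^6}$. By \eqref{eq:bern} and H\"older's inequality,
\[ \|P_Nu\|_{L^rL^\infty}\lesssim N^{\frac12-\frac2r}x_N^{p/r}b^{1-p/r}\qquad(r\ge p). \]
Expand $\int(\sum_N\|P_Nu\|_\infty)^4dt$. For $N_1\le\dots\le N_4$ use the exponents $(r,4,4,p)$, where $\frac1r+\frac1p=\frac12$. This gives
\[ \|u\|_{L^4L^\infty}^4\lesssim b^{4-p}\sum_{N_1\le\dots\le N_4}(N_1/N_4)^{\frac2p-\frac12}\sum_{i=1}^4x_{N_i}^p\lesssim b^{4-p}\|u\|_{\sX}^p . \]
Since $\|u\|_{L^{10}L^{10}}^{10}\le b^6\|u\|_{L^4L^\infty}^4$, we get \eqref{eq:Z}. For \eqref{eq:mult}, expand the time difference of the product. Put the factor carrying the difference in $L^\infty L^2$ and the others in $L^4L^\infty$. For the $L^2L^2$ norm, put all factors in $L^{10}L^{10}$.
\end{proof}

\begin{lemma}\label{lem:lin}
If $(i\partial_t-H)u=f$ on $I$ and $t_0\in I$, then $\|u\|_{\sX}\lesssim\|u(t_0)\|_{\cD^1}+\|f\|_{\sY}$.
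\end{lemma}

\begin{proof}
For $f=0$ this follows from \eqref{eq:str} and
\[ d_N^\infty(u)\lesssim\sum_K\min(N/K,K/N)\,K\|P_Ku(t_0)\|_2 . \]
So let $u(t_0)=0$. Extend $f$ by zero, and let $y_N$ be the quantity $d_N^1(f)$ computed on $\R$. We first check that $\|y\|_{\ell^2}\lesssim\|f\|_{\sY}$. We have $y_N\le d_N^1(f)+2m_N$, where
\[ m_N=N\sup_{J\subset I,\ |J|\le N^{-2}}\|f\|_{L^1_JL^2}\le\min(1,N|I|^{\frac12})\|f\|_{L^2L^2} \]
and $J$ runs over intervals. If $N^{-2}\le|I|$, compare an interval of length $N^{-2}/4$ with the four quarters of an interval of length $N^{-2}$ which contains it. This gives $m_{2N}\le\frac12m_N+2d_N^1(f)$. Hence $\|m\|_{\ell^2}\lesssim\|f\|_{\sY}$.

By mollifying in time we write $f=\sum_Kf_K$, with $K\ge1$ dyadic and
\[ K\|f_K\|_{L^1L^2}+K^{-1}\|\partial_tf_K\|_{L^1L^2}\lesssim y_K . \]
It follows that $\|f_K\|_{L^rL^2}\lesssim K^{1-2/r}y_K$ for all $r$. Let $u_K$ be the solution with forcing $f_K$. Minkowski's inequality and \eqref{eq:str} give $x_N(u_K)\lesssim(N/K)y_K$.

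For $N\ge K$ we use that
\[ i\partial_tu_K=e^{-i(t-t_0)H}f_K(t_0)+\int_{t_0}^te^{-i(t-s)H}\partial_sf_K\,ds \]
is a superposition of free solutions of total $L^2$ norm $O(Ky_K)$. So $d_N^\infty(u_K)\lesssim(K/N)y_K$. For the other two terms of $x_N$ we write $u_K=H^{-1}(i\partial_tu_K-f_K)$, and apply \eqref{eq:str} to $\partial_tu_K$ and \eqref{eq:bern} to $f_K$. This gives $x_N(u_K)\lesssim(K/N)^{1-2/p}y_K$. Schur's test concludes the proof.
\end{proof}

\begin{proposition}[Local theory]\label{prop:local}\leavevmode
\begin{enumerate}[i.]
\item Solutions are unique and conserve mass. Two solutions satisfy
\[ \|u-\tilde u\|_{L^\infty L^2}\le C(\|u\|_{\sZ},\|\tilde u\|_{\sZ})\|u(t_0)-\tilde u(t_0)\|_2 . \]
\item Let $\|u_0\|_{\cD^1}\le A$ and $\|e^{-itH}u_0\|_{\sZ(I)}\le\varepsilon\le\varepsilon(A)$. Then the solution exists on $I$ and $\|u-e^{-itH}u_0\|_{\sX}\le\varepsilon$.
\item Every solution on $I$ satisfies $\|u\|_{\sX}\le C(\|u\|_{\sZ})\|u(t_0)\|_{\cD^1}$. A solution can be continued as long as its $\sZ$ norm stays bounded.
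\item Let $(i\partial_t-H)\tilde u=F(\tilde u)+\tilde e$ on $I$, with $\|\tilde u\|_{\sX}\le A$. Suppose that
\[ \|u_0-\tilde u(t_0)\|_{\cD^1}+\|e-\tilde e\|_{\sY}\le\varepsilon\le\varepsilon(A). \]
Then $(i\partial_t-H)u=F(u)+e$, $u(t_0)=u_0$, has a unique solution on $I$, and $\|u-\tilde u\|_{\sX}\le C(A)\varepsilon$.
\item If $u(t_0)\in\cD(H)$, then $\|\partial_tu\|_{L^\infty L^2}+\|Hu\|_{L^\infty L^2}\le C(\|u\|_{\sX})\|Hu(t_0)\|_2$. Every solution conserves energy.
\end{enumerate}
\end{proposition}

\begin{proof}
Part i is the $L^2$ identity and Gronwall's inequality, since $F(u)\in L^1L^2$. Uniqueness holds in the same way with a forcing term. Part ii is a contraction argument in $\sX$ based on Lemmas \ref{lem:Z} and \ref{lem:lin}. By i and ii, every solution lies in $\sX$. On intervals where $\|u\|_{\sZ}$ is small we can absorb the last term in $\|u\|_{\sX}\lesssim\|u(t_0)\|_{\cD^1}+\|u\|_{\sZ}^4\|u\|_{\sX}$, which gives the bound in iii. A uniform bound in $\sX$ gives a limit in $\cD^1$ at the endpoint, from which ii continues the solution.

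For iv, let $w=u-\tilde u$. By \eqref{eq:mult}, the map $w\mapsto F(\tilde u+w)-F(\tilde u)$ from the ball of radius $r$ in $\sX$ to $\sY$ has Lipschitz constant $O((\|\tilde u\|_{\sZ}+r)^3(A+r))$. Split $I$ into $C(A)$ intervals on which $\|\tilde u\|_{\sZ}$ is small, and solve for $w$ by contraction on each.

For v, let $u_0=u(t_0)$. Gronwall's inequality for $u-u_0$ gives
\[ \|u(t_0+h)-u_0\|_2\le(1+o(1))|h|\,\|Hu_0+F(u_0)\|_2 . \]
Applying i to $u$ and $u(\cdot+h)$, and using \eqref{eq:agmon}, we obtain the bound on $\partial_tu$. For almost every $t$ we have $u\in\cD^1\cap L^\infty$, so we may test $Hu+F(u)=i\partial_tu$ with $\phi F(\bar u/\phi)$. By \eqref{eq:ground} the term with $H$ has nonnegative real part. Hence $\|F(u)\|_2\lesssim\|\partial_tu\|_2$, which bounds $Hu$. For such solutions the energy can be differentiated and is constant. The general case follows from iv by density.
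\end{proof}

\subsection{Global well-posedness in the energy space}

We use induction on the energy \cite{Bo99,CKSTT}, and compare concentrating solutions with Euclidean ones as in \cite{IP}. Interactions between distant frequencies are usually controlled by local smoothing, which we do not have without loss. In Lemma \ref{lem:gap} we use conservation of energy and a subdivision of time instead, in the manner of \cite{TVZ}.

Let $\Theta(a)$ be the supremum of $\|u\|_{\sZ(I)}$ over all solutions with $\cE(u)\le a$ and all $I$ with $|I|\le1$. By Proposition \ref{prop:local}, Theorem \ref{thm:gwp} follows once we know that $\Theta(a)<\infty$ for every $a$. This holds for small $a$ by Proposition \ref{prop:local}.ii. Suppose, for a contradiction, that
\[ \cE_c:=\sup\{a:\Theta(a)<\infty\}<\infty . \]
Then there are solutions $u_n$ on intervals $I_n$ with $\limsup\cE(u_n)\le\cE_c$ and $\|u_n\|_{\sZ(I_n)}\to\infty$. By subdividing we may assume $|I_n|\to0$. On a subinterval where the $\sZ$ norm equals $1$, Proposition \ref{prop:local}.iii and \eqref{eq:Z} give a time at which $\|u_n\|_6\gtrsim1$. After a translation and possibly a reversal of time,
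\begin{equation}\label{eq:bad}
I_n=[0,T_n],\qquad T_n\to0,\qquad\|u_n\|_{\sZ(I_n)}\to\infty,\qquad\|u_n(0)\|_6\gtrsim1 .
\end{equation}
We pass to subsequences freely. Let $\mu_n(J)=\|\one_J(\sqrt H)u_n(0)\|_{\cD^1}^2$.

\begin{lemma}\label{lem:gap}
There are no sequences $a_n,b_n$ with $b_n/a_n\to\infty$ such that $\mu_n([a_n,b_n])\to0$, $\mu_n([1,a_n))\gtrsim1$ and $\mu_n((b_n,\infty))\gtrsim1$.
\end{lemma}

\begin{proof}
Suppose there are. Let $f_n$ and $g_n$ be the parts of $u_n(0)$ below $a_n$ and above $b_n$. We show that the solution $\tilde u_n$ with data $f_n+g_n$ is bounded in $\sZ(I_n)$. By Proposition \ref{prop:local}.iv this contradicts \eqref{eq:bad}.

For $f,g$ in a bounded subset of $\cD^1$,
\begin{equation}\label{eq:dec}
\cE(f+g)=\cE(f)+\cE(g)+o(1)\qquad\text{as }\|Hf\|_2\|g\|_2\to0 .
\end{equation}
Indeed, $\int|f|^5|g|\to0$ by \eqref{eq:agmon}, and then $\int|f||g|^5\to0$ by H\"older's inequality. So $\cE(f_n),\cE(g_n)\le\cE_c-2c$ for some $c>0$ and large $n$. Let $A$ bound the $\sX$ norms of all solutions with energy at most $\cE_c-c$.

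Let $U_n$ be the solution with data $f_n$. Then $\|U_n\|_{\sX}\le A$, and $\partial_tU_n$ and $HU_n$ are $O(a_n)$ in $L^\infty L^2$. Fix $B$, and let $J_n\subset I_n$ be an initial interval on which $\|\tilde u_n\|_{\sZ}\le B$. On $J_n$ the difference $w_n=\tilde u_n-U_n$ is $O_B(1/b_n)$ in $L^\infty L^2$. By \eqref{eq:dec} and conservation of energy,
\begin{equation}\label{eq:Ew}
\cE(w_n(t))=\cE(g_n)+o(1)\le\cE_c-c\qquad\text{uniformly for }t\in J_n .
\end{equation}

The function $w_n$ solves the equation with forcing $e_n=F(U_n+w_n)-F(U_n)-F(w_n)$. Each monomial of $e_n$ contains both $U_n$ and $w_n$. We claim that, if $J\subset J_n$ and $\|U_n\|_{\sZ(J)}\le\varepsilon\le1$, then
\begin{equation}\label{eq:en}
\|e_n\|_{\sY(J)}\le C\varepsilon(1+\|w_n\|_{\sX(J)})^4+o(1),
\end{equation}
where $C$ does not depend on $B$. For $N\le\sqrt{a_nb_n}$ we have $d_N^1(e_n)\le2N\|e_n\|_{L^1L^2}\lesssim_BN/b_n$. For larger $N$, the terms in which the time difference falls on $U_n$ are $O_B(a_n/N)$. These two contributions are $o(1)$ in $\ell^2$. In all other terms, and in the $L^2L^2$ norm, a factor $U_n$ is measured in $\sZ(J)$. This proves \eqref{eq:en}.

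Choose $\varepsilon$ small depending only on $A$, and split $J_n$ into $C(A)$ such intervals $J$. On each of them, compare $w_n$ with the exact solution which agrees with it at the left endpoint. By \eqref{eq:Ew}, that solution has $\sX$ norm at most $A$. Now \eqref{eq:en}, Proposition \ref{prop:local}.iv and continuity in the right endpoint give $\|w_n\|_{\sX(J)}\le A+1$ for large $n$. Therefore $\|\tilde u_n\|_{\sZ(J_n)}\le C'(A)$. We take $B>C'(A)$. By continuity, $\tilde u_n$ exists on $I_n$ and satisfies this bound there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gwp}]
\textit{Step 1: localisation at one frequency.}
Let $\Delta_N$ be the Littlewood--Paley blocks of the Laplacian. We apply the refined Sobolev inequality $\|v\|_6^3\lesssim\|v\|_{\cH^1}\sup_NN^{-1}\|\Delta_Nv\|_\infty^2$ to $u_n(0)/\phi$. It gives dyadic $N_n$ and points $x_n$ with
\begin{equation}\label{eq:bubble}
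|\Delta_{N_n}(u_n(0)/\phi)(x_n)|\gtrsim N_n^{1/2}.
\end{equation}
The part of $u_n(0)$ with $\sqrt H<N_n/R$ is $O((N_n/R)^{1/2})$ in $L^\infty$. The part with $\sqrt H>RN_n$ is $O(1/(RN_n))$ in $L^2$. For a large fixed $R=R_0$ both are negligible in \eqref{eq:bubble}, so $\mu_n([N_n/R_0,R_0N_n])\gtrsim1$. It follows that
\begin{equation}\label{eq:tight}
\lim_{R\to\infty}\limsup_n\|u_n(0)-f_n\|_{\cD^1}=0,\qquad f_n:=\one_{[N_n/R,RN_n]}(\sqrt H)u_n(0).
\end{equation}
Otherwise the pigeonhole principle would produce a gap excluded by Lemma \ref{lem:gap}.

We will find $A$, independent of $R$, such that for each large $R$ the solution with data $f_n$ has $\sX(I_n)$ norm at most $A$ along a subsequence. By \eqref{eq:tight} and Proposition \ref{prop:local}.iv this contradicts \eqref{eq:bad}.

If $N_n$ is bounded, then $\|e^{-itH}f_n\|_{\sZ(I_n)}\to0$, and Proposition \ref{prop:local}.ii applies. So let $N_n\to\infty$.

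\medskip\noindent\textit{Step 2: Euclidean limits.}
We rescale all functions by $u\mapsto N_n^{-1/2}u(N_n^{-2}t,x_n+y/N_n)$ and keep their names. The norms $\sX,\sY,\sZ$ are carried along. The energy and the norms in $L^\infty L^6$, $L^4L^\infty$ and $L^{10}L^{10}$ are invariant, and the unit time interval becomes $[0,N_n^2]$. We identify the rescaled torus with the cube of side $N_n$ centred at $0$, and extend functions by zero. The operator becomes $H_n$, with form
\[ \int\phi_n^2|\nabla(u/\phi_n)|^2+N_n^{-2}|u|^2,\qquad\phi_n(y)=\phi(x_n+y/N_n)/\phi(x_n). \]
The $\phi_n$ are bounded above and below, uniformly H\"older continuous, and tend to $1$ locally uniformly.

Call a sequence $g_n$ \textit{regular} if $\|(1+H_n)g_n\|_2$ is bounded. By \eqref{eq:agmon} and the De Giorgi--Nash theorem, a regular sequence is uniformly bounded and uniformly H\"older continuous. The sequence $f_n$ is regular, with a bound that depends on $R$. We use the following principle.

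\begin{quote}
(P) Let $w_n$ be solutions on $[0,\tau_n]$, with $\tau_n$ bounded. Suppose that their $\sZ$ norms are bounded and that $w_n(0)$ is regular and converges weakly in $L^2$ to $g$. Let $w$ be the Euclidean solution with data $g$. Then $w_n-w\to0$ locally uniformly in space and uniformly in time. If $w_n(0)\to g$ in $L^2$, then $w_n-w\to0$ in $L^\infty_{[0,\tau_n]}(L^2\cap L^\infty)$. The same holds for the linear equation.
\end{quote}

To see this, note that by Proposition \ref{prop:local}.v the $w_n(t)$ are uniformly regular and $\partial_tw_n$ is bounded in $L^\infty L^2$. So subsequences converge locally uniformly to limits in $L^\infty(\cH^1\cap L^\infty)$. Testing the equation with $\phi_n\chi$, $\chi\in C_c^\infty$, shows that these limits solve the Euclidean equation. By Gronwall's inequality they equal $w$. If the data converge in $L^2$, conservation of mass gives convergence in $L^\infty L^2$, and equicontinuity then gives uniform convergence.

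\medskip\noindent\textit{Step 3: extraction of a profile.}
Let $f$ and $h$ be weak $L^2$ limits of $f_n$ and $(1+H_n)f_n$. Testing with $\phi_n\chi$ gives $h=(1-\Delta)f$. By \eqref{eq:bubble} and \eqref{eq:tight}, $\|f\|_6\gtrsim1$ uniformly for large $R$. Restrict $h$ to the cube and define the regular sequences
\[ \varphi_n=(1+H_n)^{-1}h,\qquad r_n=f_n-\varphi_n . \]
The same test shows that $\varphi_n\rightharpoonup f$. Moreover
\[ (\bar\varphi_n,(1+H_n)\varphi_n)=(\bar\varphi_n,h)\to\|f\|_2^2+\|\nabla f\|_2^2 . \]
Both parts of the left-hand side are weakly lower semicontinuous, so $\varphi_n\to f$ in $L^2$. Also $r_n\to0$ weakly and locally uniformly. Hence $(\bar r_n,H_n\varphi_n)=(\bar r_n,h-\varphi_n)\to0$ and $\|\varphi_nr_n\|_2\to0$. This gives
\[ \cE(f_n)=\cE(\varphi_n)+\cE(r_n)+o(1). \]
So for large $R$ and then large $n$ we have $\cE(\varphi_n)\le\cE_c+1$ and $\cE(r_n)\le\cE_c-c$, with $c>0$ independent of $R$. The solution $W_n$ with data $r_n$ therefore exists on $[0,N_n^2]$, and its $\sX$ norm is bounded independently of $R$. By (P), $W_n\to0$ locally uniformly in space and time.

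\medskip\noindent\textit{Step 4: evolution of the profile.}
Let $U_n$ be the solution with data $\varphi_n$, and $U$ the Euclidean solution with data $f$. By Theorem \ref{thm:ckstt}, $\|U\|_{\sZ(\R)}\le C_0$, where $C_0$ depends only on $\cE_c$. Fix $T$. If the $\sZ$ norm of $U_n$ reached $C_0+1$ at times $\tau_n\le T$, then (P) would give a contradiction. So for large $n$ the solution $U_n$ exists on $[0,T]$ with $\sZ$ norm at most $C_0+1$, and it converges there to $U$ in $L^\infty(L^2\cap L^\infty)$. The sequence $U_n(T)$ is regular, with a bound independent of $T$. We claim that
\begin{equation}\label{eq:ext}
\lim_{T\to\infty}\limsup_n\sup_{T\le t\le N_n^2}\|e^{-i(t-T)H_n}U_n(T)\|_6=0 .
\end{equation}

These functions are bounded in $L^2\cap L^\infty$, so it suffices to prove smallness in $L^2+L^\infty$. Let $\varepsilon>0$. Choose $g\in C_c^\infty(\R^3)$ within $\varepsilon$ of $\lim_{t\to\infty}e^{-it\Delta}U(t)$ in $L^2$. As in Step 3, the regular sequence $g_n=(1+H_n)^{-1}(1-\Delta)g$ converges to $g$ in $L^2$. By (P) for the linear equation,
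\[ \|U_n(T)-e^{-iTH_n}g\|_2\le2\varepsilon \]
for large $T$ and then large $n$. Split $e^{-itH_n}g$ smoothly into the parts where $\sqrt{H_n}\lesssim1/K$, where $\sqrt{H_n}\gtrsim K$, and the rest. The first is $O_g(K^{-3/2})$ in $L^\infty$ by \eqref{eq:bern}. The second is $O_g(K^{-2})+o(1)$ in $L^2$, by comparison with $g_n$. By \eqref{eq:disp}, the third is $O_{g,K}(T^{-3/2}+N_n^{-1/300})$ in $L^\infty$ for $T\le t\le N_n^2$. This proves \eqref{eq:ext}.

By \eqref{eq:ext} and \eqref{eq:Z}, Proposition \ref{prop:local}.ii applies from time $T$. So $U_n$ exists on $[0,N_n^2]$, its $\sX$ norm is bounded independently of $R$, and
\begin{equation}\label{eq:decay}
\lim_{T\to\infty}\limsup_n\sup_{t\ge T}\|U_n(t)\|_6=0 .
\end{equation}

\medskip\noindent\textit{Step 5: superposition.}
Constants in this step may depend on $R$. By Proposition \ref{prop:local}.v, $U_n(t)$ and $W_n(t)$ are uniformly regular, and their time derivatives are bounded in $L^\infty L^2$.

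Both functions are also bounded in $L^pL^\infty$. Indeed, a dyadic piece at rescaled frequency $\lambda$ is $O(\lambda^{1/2-2/p})$ in this norm by the bound in $\sX$. It is also $O(\lambda^{3/2-2/p})$ by \eqref{eq:str}, since the data are bounded in $L^2$ and the nonlinearity in $L^1L^2$. The minimum of the two bounds is summable because $p<4$.

Next, $\|U_nW_n\|_{L^\infty L^2}\to0$. On $[0,T]$ this follows from the convergence of $U_n$ and $W_n$. For $t\ge T$ it follows from \eqref{eq:decay} and the bound on $\|W_n\|_3$.

Let $e_n=F(U_n+W_n)-F(U_n)-F(W_n)$, $B_n=|U_n|+|W_n|$ and $\theta=4-p\in(0,1)$. Then $|e_n|\lesssim|U_nW_n|^\theta B_n^{5-2\theta}$, and therefore
\[ \|e_n\|_{L^1L^2}\lesssim\|U_nW_n\|_{L^\infty L^2}^\theta\|B_n\|_{L^\infty L^2}^{1-\theta}\|B_n\|_{L^pL^\infty}^p\to0 . \]
Moreover $\|e_n\|_{L^\infty L^2}+\|\partial_te_n\|_{L^1L^2}\lesssim1$. So $\|e_n\|_{L^2L^2}\to0$ and, with $\lambda=N/N_n$,
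\[ d_N^1(e_n)\lesssim\min\big(\lambda\|e_n\|_{L^1L^2},\lambda^{-1}\big). \]
Hence $\|e_n\|_{\sY}\to0$. We apply Proposition \ref{prop:local}.iv with $\tilde u=U_n+W_n$. For large $n$, the solution with data $f_n$ exists on the whole interval and has $\sX$ norm at most $\|U_n\|_{\sX}+\|W_n\|_{\sX}+1$. This bound does not depend on $R$, which is the contradiction announced in Step 1.
\end{proof}

\appendix

\section{A martingale inequality}

The following is a continuous version of the matrix Freedman inequality \cite{Tr}. For a continuous martingale $Y$ with values in the complex $d\times d$ matrices, we call
\[ [Y]_s=\Big\|\int_0^sdY\,dY^*\Big\|+\Big\|\int_0^sdY^*\,dY\Big\| \]
its bracket. The norms are operator norms, and $d=1$ is allowed.

\begin{lemma}\label{lem:mart}
Let $n\ge1$, and consider at most $N^{Cn}$ such martingales on $[0,1]$, with $Y_0=0$, $d\le N^C$ and $[Y]_1\le N^C$. With probability at least $1-N^{-100}$, all of them satisfy
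\[ \|Y_s\|\lesssim_C(n\log N)^{\frac12}\big([Y]_s^{\frac12}+N^{-10}\big)\qquad\text{for all }s\in[0,1]. \]
\end{lemma}

\begin{proof}
Replace $Y$ by the Hermitian matrix $\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$. For Hermitian $A,B$ one has $\partial_t^2\operatorname{tr}e^{A+tB}|_{t=0}\le\operatorname{tr}(e^AB^2)$. By It\^o's formula, $\operatorname{tr}\exp(\lambda Y_s-\frac{\lambda^2}2\int_0^sdY\,dY)$ is therefore a positive supermartingale. Its maximal inequality, with $\lambda=a/b$, gives
\[ \mathbb P\big(\exists s:\ \|Y_s\|\ge a,\ [Y]_s\le b\big)\le2d\,e^{-a^2/2b}. \]
Take $a^2=C'bn\log N$, and sum over the family and over dyadic $b\in[N^{-20},2N^C]$.
\end{proof}

In our applications the bound $[Y]_1\le N^C$ holds deterministically, because $\|G\|_{2\to2}\le1$ and $V$ has $O(L^3)$ modes.

\section{A refined Stein--Tomas inequality on the torus}

We use the norms of Section \ref{sec:setup}. The argument is the standard passage from bilinear to refined linear estimates, see \cite{MVV,TVV,FLS}, adapted to thick spherical shells.

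\begin{lemma}\label{lem:ST}
There is a family of $N^{O(1)}$ trigonometric polynomials $g$, depending only on $N$ and $E$, with $\|g\|_-\le1$ and the following property. If $w$ has frequencies in $|p|\le2A_0N$ and $d=\max_g|(g,w)|$, then
\[ \|w\|_4\lessapprox N^{-\frac14}\|w\|_+^{\frac78}d^{\frac18}\le N^{-\frac14}\|w\|_+ . \]
\end{lemma}

\begin{proof}
Split the ball into $O(\log N)$ shells $NR\le\omega<2NR$, with $R$ dyadic and $1\le R\lesssim N$. Split each shell into $O(1)$ narrow sectors. It suffices to treat the part of $w$ in one such piece, which we again call $w$. If $R\ll N$, then in suitable orthonormal coordinates the piece lies within vertical distance $O(R)$ of the surface in Theorem \ref{thm:tao}.

Let $Q$ be a dyadic square in the $p'$ plane, with side $\ell$ between $\ell_0\sim\sqrt{NR}$ and $O(N)$. Let $w_Q$ be the part of $w$ with $p'\in Q$. If $R\sim N$, we use a single square of side $\sim N$. In either case $w_Q$ has $O(\ell^2R)$ frequencies. So the functionals
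\[ w\mapsto cN^{\frac12}\ell^{-1}w_Q(x),\qquad x\text{ in the grid}, \]
are given by functions $g$ with $\|g\|_-\le1$, if $c$ is small. These form our family. Thus $\|w_Q\|_\infty\lesssim\ell N^{-1/2}d$.

We use the Whitney decomposition $w^2=\sum_\ell\sum_{Q\sim Q'}w_Qw_{Q'}$. Here $Q$ and $Q'$ have side $\ell$. Their distance is $\sim\ell$ if $\ell>\ell_0$, and $O(\ell_0)$ if $\ell=\ell_0$. With $q=7/4$,
\[ \|w_Qw_{Q'}\|_q\lesssim(\ell^4/N)^{-1/q}\,\ell^2R\,\|w_Q\|_2\|w_{Q'}\|_2 . \]
For $\ell=\ell_0$ this is the Hausdorff--Young inequality, since $\ell_0^4/N\sim\ell_0^2R$. For $\ell>\ell_0$, multiply both factors by a Schwartz function on $\R^3$ which is bounded below on a fundamental domain and has Fourier support in the unit ball. Each factor is then an integral of extensions from vertical translates of the surface, over an interval of length $O(R)$. Theorem \ref{thm:tao} and the inequalities of Minkowski and Cauchy--Schwarz give the bound.

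Let $a_Q=\|w_Q\|_+\sim(NR)^{1/2}\|w_Q\|_2$. Interpolating between $L^q$ and $L^\infty$,
\[ \|w_Qw_{Q'}\|_2^2\lesssim\frac N{\ell^4}\Big(\frac{\ell^2}Na_Qa_{Q'}\Big)^{\frac74}\Big(\frac{\ell^2}Nd^2\Big)^{\frac14}=N^{-1}(a_Qa_{Q'})^{\frac74}d^{\frac12}. \]
For fixed $\ell$ the sets $Q+Q'$ have bounded overlap, so the products are almost orthogonal. Each $Q$ has $O(1)$ partners, and $\sum_Qa_Q^{7/2}\le\|w\|_+^{7/2}$. Summing over the $O(\log N)$ values of $\ell$ gives $\|w\|_4^4\lessapprox N^{-1}\|w\|_+^{7/2}d^{1/2}$.
\end{proof}

\end{document}
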